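\documentclass[12pt,reqno]{amsart}
\usepackage{enumerate,amsmath,amssymb,amsfonts,fullpage}

\newtheorem{Lemma}{Lemma}
\newtheorem{Remark}{Remark}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}

\begin{document}

\title{The Large Charge Scaling Law for Conformal Field Theories without a Moduli Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Delta(q)$ be the lowest scaling dimension at charge $q$ in a conformal field theory with a $U(1)$ symmetry, in $d\ge 3$ spacetime dimensions. Effective field theory predicts that $\Delta(q)$ grows like $|q|^{d/(d-1)}$, unless the theory has a moduli space of vacua. We prove this prediction, up to multiplicative constants, for conformal nets of local algebras with the split property and a Noether current. The upper bound always holds. If the lower bound fails, for instance because of a tower of operators with dimensions linear in the charge, then there is a translation invariant state of positive energy which spontaneously breaks scale invariance. The lower bound comes from an inequality of Lieb--Thirring type: in the absence of such states, a field of dimension $[\Phi]<d$ is bounded by the power $[\Phi]/d$ of the energy. No effective description, macroscopic limit or stress tensor is assumed. We check the hypothesis on vacua in detail for the massless Dirac field.
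\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{The problem of the growth of scaling dimensions with the charge}\label{intro}

The scaling dimensions of a conformal field theory (CFT) in $d$ dimensions are its energy levels on the sphere $S^{d-1}$. When there is a $U(1)$ symmetry, one may ask for the lowest level $\Delta(q)$ with a given charge $q$. Hellerman, Orlando, Reffert and Watanabe~\cite{HORW} argued that, for large $q$, the corresponding state is generically a superfluid, and that
\begin{equation}
\Delta(q)\ \sim\ {\rm const}\times |q|^{\frac{d}{d-1}}\ .
\label{law}
\end{equation}
This is the leading term of the large charge expansion~\cite{MPRS,AOR}, which has been tested numerically for the three-dimensional $O(2)$ model~\cite{BCO}. The exponent has a simple explanation. On a sphere of radius $R$, the charge density is of order $qR^{1-d}$ and the energy density is of order $\Delta(q)R^{-d}$. Thus (\ref{law}) says that a nonzero density of charge costs a nonzero and finite density of energy.

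Free fields show that this may or may not be true. For the massless Dirac field in $d=4$, the one-particle levels of charge one are $k+\frac32$, $k\ge0$, with multiplicity $2(k+1)(k+2)$. Filling them gives $\Delta(q)\sim\frac12\left(\frac32|q|\right)^{4/3}$, which agrees with (\ref{law}) although there is no superfluid. For the free complex scalar $\phi$, all particles can occupy the lowest level, and $\Delta(q)=\frac{d-2}{2}|q|$. The scalar field has another peculiarity. The shifts $\phi\mapsto\phi+v$ produce a continuous family of vacua, or {\em moduli space}, on which scale invariance is spontaneously broken. The two peculiarities also occur together in many supersymmetric theories.

It is therefore expected that a moduli space is the {\em only} obstruction to (\ref{law}). See~\cite[\S2 and \S5]{JMZ}, and the conjecture formulated in~\cite{Moser}. This is a statement about all CFTs, and effective field theory cannot decide it, because it takes the phase of matter at large charge as an input. Our theorem establishes it, with two-sided bounds in place of asymptotics, from the axioms of local quantum physics. We describe the setting first and state the theorem in \S\ref{resultssec}. Related work is discussed in \S\ref{context}.

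\subsection{Nets of local algebras}\label{netsec}

Throughout, $d\ge3$ and $s=d-1$. For $x=(x^0,\bx)\in\R^d$ we set $\|x\|=|x^0|+|\bx|$, so that $O_r=\{\|x\|<r\}$ is a double cone and $O_r+O_{r'}=O_{r+r'}$. We identify $\bx\in\R^s$ with $(0,\bx)$. The Minkowski product is $p\cdot x$, and $|p|$ is the Euclidean norm. The letter $n$ always denotes a null vector $(1,\mathbf{n})$ with $|\mathbf{n}|=1$. For a function $f$ on $\R^d$ we let
\[
\widehat f(p)=\int dx\ e^{ip\cdot x}f(x)\qquad{\rm and}\qquad f_\lambda(x)=\lambda^{-d}f(x/\lambda)\ .
\]
We write $X\lesssim Y$ if $X\le CY$, where $C$ only depends on the theory and on objects which have been fixed.

We use the usual framework~\cite{Haag}, with fermions allowed.

\smallskip
\noindent{\bf N1:} There is an isotonous net $O\mapsto\cF(O)$ of $\mathbb{Z}_2$-graded von Neumann algebras on a separable graded Hilbert space $\cH$, indexed by double cones. The even part $\cA(O)$ commutes with $\cF(O')$ when $O$ and $O'$ are spacelike separated.

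\noindent{\bf N2:} The net is covariant under a continuous, even, unitary representation of the covering group of Poincar\'e transformations and dilations. The translations $U(x)=e^{iP\cdot x}$ have spectrum in the closed forward cone. There is an invariant unit vector $\Omega$, which spans the translation invariant vectors, is cyclic for the net, and is separating for each $\cF(O)$.

\noindent{\bf N3:} (Split property~\cite{DL}, for one pair of regions.) For some $r_0$ there is a type~I factor $\mathcal{M}$, invariant under the grading, with $\cF(O_2)\subset\mathcal{M}\subset\cF(O_{r_0})$.

\smallskip
We write $H=P^0$, $\omega=\langle\Omega,\,\cdot\,\Omega\rangle$, $\alpha_x={\rm Ad}\,U(x)$, and $\delta_\lambda={\rm Ad}\,U_\lambda$ for dilations. Thus $\delta_\lambda\cA(O)=\cA(\lambda O)$ and $\delta_\lambda(P)=\lambda P$. An operator is called {\em local} if it lies in some $\cA(O)$. For $h\in L^1(\R^d)$ we let $A(h)=\int dx\ h(x)\alpha_x(A)$. This operator changes the energy-momentum by an amount in ${\rm supp}\,\widehat h$.

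We will use two classical consequences of (N1) and (N2). The state $\omega$ clusters in spatial directions. Moreover $\bigcap_{r>0}\cA(O_r)=\mathbb{C}1$ (see~\cite{Wightman,Roberts}), so that
\begin{equation}
Y_j\in\cA(O_{\rho_j}),\quad\|Y_j\|\le1,\quad\rho_j\to0\qquad\Longrightarrow\qquad Y_j-\omega(Y_j)\to0\ \ {\rm weakly.}
\label{point}
\end{equation}

\subsection{Broken vacua}

Let $\fA$ be the norm closure of the local operators $A$ for which $x\mapsto\alpha_x(A)$ is norm continuous. It contains $A(h)$ for all local $A$ and all $h\in L^1$. A {\em vacuum} is a translation invariant state $\sigma$ on $\fA$ whose GNS representation has energy-momentum spectrum in the closed forward cone. The last requirement is equivalent to
\begin{equation}
\sigma\left(A(h)^*A(h)\right)=0\quad\mbox{for all local $A$, all $n$, and all } \widehat h\in C_{\rm c}^\infty(\{n\cdot p<0\})\ .
\label{vaccrit}
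\end{equation}
We say that $\sigma$ is {\em normal at short distances} if, for some $r>0$, it is continuous for the weak operator topology on the unit ball of $\fA\cap\cA(O_r)$. A {\em broken vacuum} is a vacuum $\sigma\neq\omega$ which is normal at short distances.

The name is justified by (\ref{point}), which gives $\sigma\circ\delta_\lambda\to\omega$ as $\lambda\to0$. A broken vacuum thus has the original CFT as its ultraviolet limit. Its dilates $\sigma\circ\delta_\lambda$, $\lambda>0$, are pairwise distinct, and they form a ray of vacua issuing from $\omega$. By ``no moduli space'' we mean the following hypothesis.

\smallskip
\noindent{\bf NM:} There is no broken vacuum.

\subsection{Pointlike fields and the charge}\label{fieldsec}

Following~\cite{FH}, a {\em pointlike field} of dimension $[\Phi]\ge0$ is a translation covariant linear map $f\mapsto\Phi(f)$ from $\mathcal{S}(\R^d)$ to operators on $C^\infty(H)$ with the following properties.
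\begin{itemize}
\item $\delta_\lambda(\Phi(f))=\lambda^{[\Phi]}\Phi(f_\lambda)$.
\item For each $k$ there is a $k'$ such that $\|(1+H)^k\Phi(f)(1+H)^{-k'}\|$ is bounded by a Schwartz seminorm of $f$.
\item If $f$ is real and supported in $O$, then $\Phi(f)$ is symmetric and its closure is affiliated with $\cA(O)$.
\end{itemize}
No particular order is required in these energy bounds. Our last two hypotheses are as follows.

\smallskip
\noindent{\bf C1:} The representation in (N2) extends to a continuous even representation $U$ of the covering of the conformal group, which fixes $\Omega$ and acts locally. Namely, if $\overline{O}\subset O'$, then $U(g)\cF(O)U(g)^*\subset\cF(O')$ for $g$ near the identity.

\noindent{\bf C2:} There is an even self-adjoint operator $Q$ with $1\in{\rm spec}\,Q\subset\mathbb{Z}$, such that $e^{itQ}$ fixes $\Omega$, commutes with $U$, and preserves each $\cF(O)$. It is the charge of a current, in the sense that
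\begin{equation}
Q=\sum_{i=1}^{m}U(g_i)\,J_i(f_i)\,U(g_i)^*
\label{noether}
\end{equation}
as forms on the smooth vectors of $U$. Here the $J_i$ are pointlike fields of dimension $d-1$, the $f_i$ are in $C_{\rm c}^\infty(\R^d)$, and the $U(g_i)$ commute with the conformal Hamiltonian $D=\frac12(P^0+K^0)$.

\smallskip
Formula (\ref{noether}) is the identity $Q=\int_{S^{d-1}}J^0$ on the cylinder $\R\times S^{d-1}$, averaged over a short time and cut by a partition of unity. The $g_i$ are rotations of the sphere which relate the pieces to Minkowski space. The generator $K^0$ is unitarily equivalent to $H$, and therefore $H\le2D$. We define $\Delta(q)$ as the bottom of the spectrum of $D$ in the subspace $Q=q$.

\subsection{Statement of results}\label{resultssec}

\begin{Theorem}\label{maintheorem}
Let $d\ge3$ and assume (N1)--(N3), (C1) and (C2).
\begin{enumerate}
\item There is a $C>0$ such that $\Delta(q)\le C\,|q|^{\frac{d}{d-1}}$ for all $q\in\mathbb{Z}$.
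\item Assume (NM). For every pointlike field $\Phi$ with $[\Phi]<d$ and every $f\in C_{\rm c}^\infty(\R^d)$, there is a $C>0$ such that, for all unit vectors $\psi\in C^\infty(H)$,
\[
|\langle\psi,\Phi(f)\psi\rangle|\le C\,\left(1+\langle\psi,H\psi\rangle\right)^{\frac{[\Phi]}{d}}\ .
\]
\item Assume (NM). There is a $c>0$ such that $\Delta(q)\ge c\,|q|^{\frac{d}{d-1}}-1$ for all $q\in\mathbb{Z}$.
\end{enumerate}
\end{Theorem}

Part (1) uses neither (N3) nor (\ref{noether}). Part (2) uses neither (C1) nor (C2), so scale invariance is enough for it. The contrapositive of Part (3) is a criterion for spontaneous symmetry breaking which only involves the spectrum.

\begin{Corollary}\label{coro}
Under the hypotheses (N1)--(N3), (C1) and (C2), suppose that
\[
\liminf_{|q|\to\infty}\ |q|^{-\frac{d}{d-1}}\Delta(q)=0\ .
\]
Then the theory has a broken vacuum. This is the case, in particular, if there is an infinite tower of operators whose dimensions grow linearly with the charge.
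\end{Corollary}

\begin{Remark}
The theorem determines the exponent in (\ref{law}). We do not prove that $|q|^{-d/(d-1)}\Delta(q)$ converges, nor that the growth is exactly linear when (\ref{law}) fails. The vacuum in Corollary~\ref{coro} is translation invariant and satisfies the relativistic spectrum condition. We do not claim that it is Lorentz invariant, or normal on large double cones.
\end{Remark}

\subsection{Wider context and structure of the article}\label{context}

\subsubsection{Earlier work on large charge and moduli spaces}

The closest model-independent study is the bootstrap analysis of Jafferis, Mukhametzhanov and Zhiboedov~\cite{JMZ}. They assume that correlators in heavy states have a macroscopic limit. They observe that this requires the coefficient of a light operator $\Phi$ in a state of dimension $\Delta$ to be $O(\Delta^{[\Phi]/d})$, and that the current violates this bound if $\Delta(q)$ grows more slowly than in (\ref{law}). Part (2) of Theorem~\ref{maintheorem} proves that bound, in smeared form and for $[\Phi]<d$, under (NM). The free fermion case is discussed in~\cite{KMPR}.

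Cuomo, Rastelli and Sharon~\cite{CRS} used effective field theory to show that a moduli space on which the $U(1)$ symmetry is broken implies a linear tower. This is a necessary condition for the breaking of conformal symmetry, whereas Corollary~\ref{coro} is a sufficient one. Convexity properties of $\Delta(q)$ are studied in~\cite{AP,PS}. We are not aware of an earlier derivation of Part (1) or Part (3) from general axioms.

For free fermions, the analogue of Part (2) for the density is the Lieb--Thirring inequality~\cite{LT}, in the relativistic version of Daubechies~\cite{Daubechies}. There the source of the inequality is the Pauli principle. Here it is the absence of broken vacua. The set of vacua of a general local net has been investigated by Buchholz and Wanzenberg~\cite{BW}, and its reduction to one point under phase space conditions by Dybalski~\cite{Dybalski}.

\subsubsection{The method and where its ingredients came from}

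A compactness argument shows that homogeneous states of small energy density are close to vacua. This does not bound the charge, for two reasons. The current is unbounded, so the charge could be carried by rare events at much smaller scales. Also, the limiting vacuum could be a singular one, like the state ``$v=\infty$'' of the free scalar, about which (NM) says nothing.

We handle rare events by conditioning on them. If an event is much more likely than both its vacuum probability and the energy density, then conditioning on it produces, in the limit, a singular vacuum. Before the limit, however, the conditioned state is normal, and so it looks like $\omega$ at very short distances. Somewhere in between there must be a crossover, and we show that a crossover produces a broken vacuum. Since the number of intermediate scales is unbounded, this requires an estimate which is summable over scales. That is where $d\ge3$ is used. The outcome is a bound for all local observables, from which pointlike fields are recovered by a telescopic sum.

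The energy enters through Buchholz's harmonic analysis of local operators~\cite{Buchholz}. We also use the analyticity argument of Reeh and Schlieder. Lemma~\ref{irlemma} is a variant, for approximate vacua, of the cluster estimate of Araki, Hepp and Ruelle~\cite{AHR}, proved here with the double commutator sum rule. Taking limits of states on operators with bounded energy transfer is in the spirit of~\cite{BV}. Obtaining a one-step improvement by compactness and then iterating it over scales is a familiar scheme in elliptic regularity (see, e.g.,~\cite{AL}).

\subsubsection{Structure of the article}

In \S\ref{warmup} we prove the upper bound, which is independent of the rest. In \S\ref{reduction} we introduce averaged states, describe the set of vacua under (NM), and state Proposition~\ref{mainprop}. This proposition is the core of the article and is proved in \S\ref{mainestimate}. In \S\ref{finish} we deduce Parts (2) and (3) of Theorem~\ref{maintheorem}. The massless Dirac field is treated in \S\ref{example}.

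\section{A warm-up: the upper bound}\label{warmup}

We try to add one unit of charge in each of about $q$ cells of size $q^{-1/s}$, and we stop as soon as the total is right. Let $q\ge1$.

By cyclicity and averaging over $U(1)$, some $\cF(O)$ contains a nonzero operator $A$ which is even or odd and raises $Q$ by one. We average $U(g)AU(g)^*$ against a smooth approximate identity of the conformal group. By (C1), we may thus assume that $g\mapsto U(g)AU(g)^*$ is smooth in norm. We normalize $A$ so that $\|A\|\le\frac12$, and set $\beta=\omega(A^*A)>0$.

Let $N=\lceil2q/\beta\rceil$. For $\lambda$ a small constant times $N^{-1/s}$, there are points $\bx_1,\ldots,\bx_N$ in the unit ball such that the operators $A_i=\alpha_{\bx_i}\delta_\lambda(A)$ are localized in mutually spacelike regions. Let $A_i'=(1-A_i^*A_i)^{1/2}$. The generator $U_\lambda^*U(\bx_i)^*D\,U(\bx_i)U_\lambda$ comes from a Lie algebra element of norm $O(\lambda^{-1})$. Hence $\|[D,A_i]\|+\|[D,A_i']\|\lesssim\lambda^{-1}$.

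Define isometries $W_i:\cH\otimes\ell^2(\{0,1\}^{i-1})\to\cH\otimes\ell^2(\{0,1\}^{i})$ by
\[
W_i(\psi\otimes|b\rangle)=
\begin{cases}
A_i\psi\otimes|b1\rangle+A_i'\psi\otimes|b0\rangle&\mbox{if the word $b$ has fewer than $q$ ones,}\\
\psi\otimes|b0\rangle&\mbox{otherwise.}
\end{cases}
\]
Let $\Psi=W_N\cdots W_1\Omega$, and let $D$ act on the first tensor factor. Since $\|[D,W_i]\|\lesssim\lambda^{-1}$ and $D\Omega=0$, we have $\|D\Psi\|\lesssim N\lambda^{-1}$. Let $\Psi_q$ be the component of $\Psi$ on words with exactly $q$ ones. It has charge $q$, and so
\[
\Delta(q)\,\|\Psi_q\|\le\|D\Psi_q\|\le\|D\Psi\|\lesssim q^{1+\frac1s}\ .
\]

It remains to bound $\|\Psi_q\|$ from below. Run the same construction without the stopping rule. The squared norms of the components define a probability on words, and $\|\Psi_q\|^2$ is the probability of seeing at least $q$ ones. By locality, $A_i^*A_i$ commutes with $A_j$ and $A_j'$ for $j\neq i$, so each letter is a one with probability $\beta$. The number of ones is at most $N$ and has mean $\beta N\ge2q$. Therefore $\|\Psi_q\|^2\ge\beta/2$.

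For negative $q$ one uses $A^*$, and $\Delta(0)=0$. This proves Part (1) of Theorem~\ref{maintheorem}. \qed

\section{From energy to rare events}\label{reduction}

\subsection{Averaged states}

Let $\cK=L^2(\R^d;\cH)$. Bounded operators on $\cH$, translations and dilations act on $u\in\cK$ by
\[
(Au)(x)=\alpha_x(A)u(x),\qquad(V(y)u)(x)=u(x+y),\qquad(\sU_\lambda u)(x)=\lambda^{-\frac d2}U_\lambda u(x/\lambda)\ .
\]
The first formula defines a normal representation of $B(\cH)$. If we write $V(y)=e^{i\sP\cdot y}$, then
\[
V(y)AV(y)^*=\alpha_y(A),\qquad\sU_\lambda A\,\sU_\lambda^*=\delta_\lambda(A),\qquad\sU_\lambda\sP\,\sU_\lambda^*=\lambda\sP\ .
\]
The spectrum of $\sP$ is all of $\R^d$. We denote spectral projections by $\one\{\cdots\}$.

Fix a function $w>0$ on $\R^d$ such that $\int w^2=1$, the support of $\widehat w$ is in $\{|p|\le1\}$, $w$ is comparable to $(1+|x|)^{-d-1}$, and $|\nabla w|\lesssim w$. One obtains it by convolving $(1+|x|^2)^{-(d+1)/2}$ with a nonnegative Schwartz function whose Fourier transform has small support. Given $R\ge1$ and a unit vector $\psi\in C^\infty(H)$, we define
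\begin{equation}
\xi(x)=R^{-\frac d2}w(x/R)\,\psi,\qquad\varphi(A)=\langle\xi,A\xi\rangle,\qquad e=R^{-s}\langle\psi,H\psi\rangle\ .
\label{avstate}
\end{equation}
We call $\varphi$ an {\em averaged state} with {\em energy density} $e$. The $\sP$-spectrum of $\xi$ lies in $\{|p|\le1\}$. There is a constant $C_0\ge1$, independent of $\psi$ and $R$, such that
\begin{equation}
C_0^{-1}\varphi(A)\le\varphi(\alpha_y(A))\le C_0\,\varphi(A)\qquad{\rm for}\ A\ge0,\ \|y\|\le1\ .
\label{slow}
\end{equation}
For $\lambda\le1$, the state $\varphi\circ\delta_\lambda$ is the averaged state built from $R/\lambda$ and $U_\lambda^*\psi$. Its energy density is $\lambda^de$.

\begin{Lemma}\label{buchholz}
For $\xi$ as in (\ref{avstate}), and for all $n$, $r\ge1$, $\nu\ge8$ and $A\in\cA(O_r)$,
\[
\|\one\{n\cdot\sP<-\nu\}\,A\xi\|^2\lesssim e\,r^s\,\nu^{-1}\|A\|^2\ .
\]
\end{Lemma}

\noindent{\bf Proof:}
By summing over dyadic values of $\nu$, it is enough to treat the projection on $\{-2\nu\le n\cdot\sP<-\nu\}$. Take $h\in\mathcal{S}(\R)$ such that $k\mapsto\int dt\ e^{ikt}h(t)$ is supported in $(-4,-\frac14)$ and equals one on $[-3,-\frac12]$. Let $B=\int dt\ \nu h(\nu t)\alpha_{tn}(A)$ and $B_\bx=\alpha_\bx(B)$. Since $|n\cdot\sP|\le2$ on $\xi$, the vectors $A\xi$ and $B\xi$ have the same projection. By locality,
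\[
c_B=\int d\bx\ \|[B,B_\bx^*]\|\lesssim r^s\|A\|^2\ .
\]

We now work in $\cH$ and follow~\cite[Lemma 2.2]{Buchholz}. Let $N=\int_Zd\bx\ B_\bx^*B_\bx$ with $Z\subset\R^s$ compact. Let $\gamma_k$ be the supremum of $\langle\chi,N\chi\rangle$ over unit vectors $\chi$ on which $n\cdot P<(k+1)\nu/4$. The operator $B$ lowers $n\cdot P\ge0$ by at least $\nu/4$, so $\gamma_0=0$. For $k\ge1$ and such a vector $\chi$, commuting $B_\bx$ past $B_\by^*$ gives
\[
\langle\chi,N\chi\rangle^2\le\|N\chi\|^2\le\int_{Z^2}d\bx\,d\by\ \|B_\by B_\bx\chi\|^2+c_B\langle\chi,N\chi\rangle\le(\gamma_{k-1}+c_B)\langle\chi,N\chi\rangle\ .
\]
Hence $\gamma_k\le kc_B$. Let $\psi_k$ be the component of $\psi$ with $k\nu/4\le n\cdot P<(k+1)\nu/4$. The vectors $B_\bx\psi_k$ and $B_\bx\psi_{k'}$ are orthogonal if $|k-k'|\ge16$. Since $n\cdot P\le2H$, we get
\[
\int d\bx\ \|B_\bx\psi\|^2\lesssim c_B\sum_{k\ge0}k\|\psi_k\|^2\lesssim c_B\,\nu^{-1}\langle\psi,H\psi\rangle\ .
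\]
The same bound holds for the time translates of $\psi$. Finally,
\[
\|B\xi\|^2=R^{-d}\int dx\ w(x/R)^2\,\|\alpha_x(B)\psi\|^2\qquad{\rm and}\qquad R^{-d}\int dx^0\ \sup_\bx w(x/R)^2\lesssim R^{-s}\ ,
\]
which gives the result.
\qed

\subsection{A detector of normality}

The restriction of $\omega$ to the type~I factor $\mathcal{M}$ has a density matrix, which is invariant under the grading. Let $E$ be an even minimal projection of $\mathcal{M}$ onto an eigenvector with eigenvalue $a>0$. Then $E\in\cA(O_{r_0})$, $\omega(E)=a$, and
\begin{equation}
\|AE\|\le a^{-\frac12}\|A\Omega\|\qquad{\rm for\ all}\ A\in\cA(O_2)\ .
\label{detector}
\end{equation}
From now on $g$ denotes a fixed nonnegative function in $C_{\rm c}^\infty(O_{1/2})$ with integral one. We set $F=E(g)$ and $r_1=r_0+1$. Thus $F\in\fA\cap\cA(O_{r_1})$, $0\le F\le1$ and $\omega(F)=a$.

\begin{Lemma}\label{structure}
Assume (NM). Every vacuum has the form $\sigma=t\omega+\sigma_0$, where $t=\sigma(F)/a$ and $\sigma_0$ is a positive translation invariant functional with $\sigma_0(\delta_\lambda(F))=0$ for all $\lambda>0$.
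\end{Lemma}

\noindent{\bf Proof:}
Let $(\pi,U_\sigma,\Omega_\sigma)$ be the GNS representation. Let $\mathcal{N}$ be the space of vectors annihilated by $\pi(\alpha_y(F))$ for all $y$. For any vector $u$, the spectrum condition makes $y\mapsto\pi(F)U_\sigma(-y)u$ the boundary value of a function which is analytic in a tube. Hence $u\in\mathcal{N}$ as soon as $\pi(\alpha_y(F))u=0$ for $y$ in a nonempty open set. Taking this set far away in a spatial direction, we see that $\mathcal{N}$ is invariant under $\pi(\fA)$. It is also translation invariant. Decomposing $\Omega_\sigma$ along $\mathcal{N}^\perp\oplus\mathcal{N}$ thus gives $\sigma=\sigma'+\sigma''$. Both terms are nonnegative multiples of vacua, and $\sigma''(F)=0$.

By the same analyticity, the ranges of the $\pi(\alpha_y(F))$ with $y\in O_{1/2}$ span a dense subspace of $\mathcal{N}^\perp$. If $u$ is in this subspace, (\ref{detector}) gives $\|\pi(A)u\|\le C_u\|A\Omega\|$ for $A\in\fA\cap\cA(O_1)$. On that algebra, $\langle u,\pi(A)u\rangle$ is therefore of the form $\langle\Psi,A\Omega\rangle$ with $\Psi\in\cH$. Weak continuity on the unit ball is preserved by norm limits, so $\sigma'$ is normal at short distances. By (NM), $\sigma'=(\sigma(F)/a)\,\omega$.

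Apply this to the vacuum $\sigma\circ\delta_\lambda$. We obtain $\sigma\ge t_\lambda\omega$, with $t_\lambda=\sigma(\delta_\lambda(F))/a$. Evaluating on $\delta_\mu(F)$ gives $t_\mu\ge t_\lambda$ for all $\lambda$ and $\mu$. So $t_\lambda$ is constant, which is the claim.
\qed

\subsection{The main proposition}

Think of an operator $0\le A\le1$ as a rare event, and of $\varphi(A(g)^2)$ as the probability that it persists over a unit of time and space. The following estimate says that such a persistent event is paid for either by vacuum fluctuations or by energy.

\begin{Proposition}\label{mainprop}
Assume (NM). For every $\eta>0$ there is a $C_\eta$ such that
\[
\varphi\left(A(g)^2\right)\le\eta\,\varphi(A)+C_\eta\left(\omega(A)+e\right)
\]
for all averaged states $\varphi$ with energy density $e$, and all $A\in\cA(O_{1/2})$ with $0\le A\le1$.
\end{Proposition}

\section{The main estimate}\label{mainestimate}

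We assume (NM) throughout this section.

\subsection{Approximate vacua}

Let $0<\epsilon\le1$. A vector $\xi\in\cK$, not necessarily of the form (\ref{avstate}), is called an {\em $\epsilon$-vacuum} if $\|\xi\|\le1$, $\|\,|\sP|\,\xi\|\le\epsilon$, and
\[
\|\one\{n\cdot\sP<-\epsilon\}\,A\xi\|\le\epsilon\|A\|\qquad\mbox{for all $n$ and all } A\in\cA(O_{1/\epsilon})\ .
\]
The condition becomes weaker as $\epsilon$ increases. It implies $\|V(x)\xi-\xi\|\le\epsilon\|x\|$.

\begin{Lemma}\label{limits}
Let $\xi_i$ be $\epsilon_i$-vacua of norm one, with $\epsilon_i\to0$. Every weak-$*$ limit point of the corresponding states on $\fA$ is a vacuum.
\end{Lemma}

\noindent{\bf Proof:}
Translation invariance is clear. For $A$ and $h$ as in (\ref{vaccrit}) and $i$ large,
\[
A(h)\xi_i=\int dx\ h(x)V(x)AV(-x)\xi_i=\widehat h(\sP)A\xi_i+O(\epsilon_i)=O(\epsilon_i)\ .
\]
\qed

\subsection{An infrared bound}

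Let $F_*$ be either $F$ or $\delta_{1/2}(F)$. For $\ell\ge r_1$, let $m_\ell=m_\ell[F_*]$ be the average of $\alpha_\bx(F_*)$ over the spatial ball $|\bx|\le\ell$. Then $m_\ell\in\fA\cap\cA(O_{2\ell})$ and $0\le m_\ell\le1$. On an approximate vacuum, these averages hardly depend on the size and position of the ball.

\begin{Lemma}\label{irlemma}
Fix a Lipschitz function $f$ on $[0,1]$. If $\xi$ is an $\epsilon$-vacuum, $r_1\le\ell\le\ell'\le\frac{1}{2\epsilon}$, and $\|x\|,\|y\|\le20\ell'$, then
\[
\left\|\left(\alpha_y(f(m_\ell))-\alpha_x(f(m_{\ell'}))\right)\xi\right\|\lesssim\ell^{-\frac12}\|\xi\|+(\epsilon\ell')^{\frac12}\ .
\]
\end{Lemma}

\noindent{\bf Proof:}
Let $u=m_\ell\xi$. The derivatives of $x\mapsto\alpha_x(m_\ell)$ are bounded uniformly in $\ell$, so $\|\,|\sP|\,u\|\lesssim1$. Let $\dot m_\ell=i[\sP^0,m_\ell]$. By locality, $\|[m_\ell,\dot m_\ell]\|\lesssim\ell^{-s}$. Therefore
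\[
\langle u,\sP^0u\rangle={\rm Re}\,\langle m_\ell^2\xi,\sP^0\xi\rangle+\frac1{2i}\langle\xi,[m_\ell,\dot m_\ell]\xi\rangle\lesssim\epsilon+\ell^{-s}\|\xi\|^2\ .
\]
For the negative part of $n\cdot\sP$ we have
\[
\langle u,(n\cdot\sP)_-u\rangle\le\epsilon+\|\one\{n\cdot\sP<-\epsilon\}u\|\ \|n\cdot\sP\,u\|\lesssim\epsilon\ .
\]
Let $\mathbf{n}$ run over the $2s$ coordinate directions. Then $|p|\lesssim\sum_n|n\cdot p|=2sp^0+2\sum_n(n\cdot p)_-$, and so $\langle u,|\sP|u\rangle\lesssim\epsilon+\ell^{-s}\|\xi\|^2$. We now use $|e^{it}-1|^2\le2|t|$ and $s\ge2$. For $\|x\|\le50\ell$ we obtain
\begin{equation}
\|(\alpha_x(m_\ell)-m_\ell)\xi\|\le\|V(x)u-u\|+\epsilon\|x\|\lesssim\ell^{-\frac12}\|\xi\|+(\epsilon\ell)^{\frac12}\ .
\label{onescale}
\end{equation}

Suppose $\ell'\le2\ell$. The average of $\alpha_\bx(m_\ell)$ over $|\bx|\le\ell'$ equals the average of $\alpha_\bx(m_{\ell'})$ over $|\bx|\le\ell$. Hence $\|(m_\ell-m_{\ell'})\xi\|$ also satisfies the bound (\ref{onescale}). For general $\ell'$ we sum over the intermediate dyadic radii. We then use (\ref{onescale}) at radius $\ell'$, together with $\|V(-y)\xi-\xi\|\lesssim\epsilon\ell'$. This proves the claimed bound for $f(t)=t$, even when $\|x\|\le30\ell'$.

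For general $f$, choose a spatial vector $z$ of length $30\ell'$. The operator $\alpha_z(m_{\ell'})$ commutes with both $\alpha_y(m_\ell)$ and $\alpha_x(m_{\ell'})$. For commuting self-adjoint operators, $\|(f(S)-f(T))\xi\|\le{\rm Lip}(f)\|(S-T)\xi\|$. We apply this twice.
\qed

\subsection{Comparison of neighboring scales}

Let $G$ be the continuous function which equals $0$ on $[0,\frac a3]$, equals $1$ on $[\frac{2a}3,1]$, and is affine in between. The operator $G(m_\ell)$ tests whether a state looks normal at the scale of $F_*$. The next lemma says that tests at two neighboring scales rarely disagree. Its proof is by compactness, but it gives a power of $\ell$, because we condition on the disagreement before taking the limit.

\begin{Lemma}\label{twoscales}
Let $F_1,F_2$ be $F,\delta_{1/2}(F)$ in either order. If $\ell$ is large enough, $\ell_1,\ell_2\in[\frac\ell2,\ell]$, and $\xi$ is an $\ell^{-2}$-vacuum, then
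\[
\left\|\left(1-G(m_{\ell_2}[F_2])\right)G(m_{\ell_1}[F_1])\,\xi\right\|\lesssim\ell^{-\frac14}\ .
\]
\end{Lemma}

\noindent{\bf Proof:}
Let $S=1-G(m_{\ell_2}[F_2])$, $T=G(m_{\ell_1}[F_1])$ and $v=ST\xi$. We write $\approx$ for equality up to $O(\ell^{-1/2})$ in norm. Fix a spatial vector $z$ of length $10\ell$. For $\|x\|\le\ell$, Lemma~\ref{irlemma} and locality give
\[
V(x)v\approx\alpha_x(S)\alpha_x(T)\xi\approx\alpha_x(S)\alpha_z(T)\xi=\alpha_z(T)\alpha_x(S)\xi\approx\alpha_z(TS)\xi\ .
\]
The last vector does not depend on $x$. Iterating at most ten times, we get
\begin{equation}
V(x)v\approx v\qquad{\rm for}\ \|x\|\le10\ell\ .
\label{almostinv}
\end{equation}
Let $v'=\int dx\ g_\ell(x)V(x)v$. Then $v'\approx v$ and $\|\,|\sP|\,v'\|\lesssim\ell^{-1}$. For $A\in\cA(O_\ell)$ and $x\in{\rm supp}\,g_\ell$ we have $AV(x)v=V(x)\,\alpha_{-x}(A)ST\,\xi$, with $\alpha_{-x}(A)ST\in\cA(O_{2\ell})$. It follows that $v'$ is a $C\ell^{-1}$-vacuum for some constant $C$.

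Suppose that the lemma is false. Then, for one of the two orders, $\ell^{1/4}\|v\|\to\infty$ along a sequence of choices of $\ell,\ell_1,\ell_2,\xi$. In particular $\ell\to\infty$. The unit vector $\widetilde v=v'/\|v'\|$ is an $\epsilon$-vacuum with $\epsilon=o(\ell^{-3/4})$, and it differs from $v/\|v\|$ by $o(1)$. By Lemmas~\ref{limits} and~\ref{structure}, the corresponding states have a limit point $\sigma=t\omega+\sigma_0$. We show that $t\le\frac23$ and that $t=1$.

Since $v$ is in the range of $S$, we have $\langle v,m_{\ell_2}[F_2]v\rangle\le\frac{2a}3\|v\|^2$. By (\ref{almostinv}), the left-hand side equals $\langle v,F_2v\rangle+o(\|v\|^2)$. Thus $ta=\sigma(F_2)\le\frac{2a}3$.

Now let $f(\tau)=(1-3\tau/a)_+$, and let all averages be those of $F_1$. Note that $Tf(m_{\ell_1})=0$. By locality and Lemma~\ref{irlemma} for the vector $\xi$,
\[
\alpha_z(f(m_{\sqrt\ell}))\,v=ST\left(\alpha_z(f(m_{\sqrt\ell}))-f(m_{\ell_1})\right)\xi=O(\ell^{-\frac14})\ .
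\]
With (\ref{almostinv}), this gives $\|f(m_{\sqrt\ell})\widetilde v\|\to0$. Fix $L\ge r_1$ and apply Lemma~\ref{irlemma} to the vector $\widetilde v$, with radii $L$ and $\sqrt\ell$. Since $\epsilon\sqrt\ell\to0$, we obtain $\sigma(f(m_L)^2)\lesssim L^{-1}$. On the other hand, $\sigma_0(m_L)=0$ and $f(\tau)^2\ge1-6\tau/a$. Hence $\sigma(f(m_L)^2)\ge\sigma_0(1)=1-t$. Letting $L\to\infty$ gives $t=1$, a contradiction.
\qed

\subsection{The sum over scales}

For large integers $j$, let
\[
\ell_j=2^{j/6}\qquad{\rm and}\qquad M_j=\delta_{2^{-j}}\left(m_{\ell_j}[F]\right)\ .
\]
Thus $M_j$ averages more and more detectors over a smaller and smaller region.

\begin{Lemma}\label{telescope}
For every $\Lambda>0$ there is a $j_0$ with the following property. Let $\chi\in\cK$ have norm at most one and $\sP$-spectrum in $\{|p|\le\Lambda\}$. Suppose that
\[
\|\one\{n\cdot\sP<-\nu\}\,A\chi\|^2\le\nu^{-1}\|A\|^2\qquad\mbox{for all $n$, $\nu\ge8$ and } A\in\cA(O_1)\ .
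\]
Then $\langle\chi,G(M_{j_0})\chi\rangle\ge\|\chi\|^2-\frac14$.
\end{Lemma}

\noindent{\bf Proof:}
Let $\lambda=2^{-j}$, $\epsilon=\lambda^{1/3}=\ell_j^{-2}$ and $\xi=\sU_\lambda^*\chi$. Take $j$ large in terms of $\Lambda$. Then $\|\,|\sP|\,\xi\|\le\lambda\Lambda\le\epsilon$. If $A\in\cA(O_{1/\epsilon})$, then $\delta_\lambda(A)\in\cA(O_1)$ and
\[
\|\one\{n\cdot\sP<-\epsilon\}A\xi\|=\|\one\{n\cdot\sP<-\epsilon/\lambda\}\,\delta_\lambda(A)\chi\|\le(\lambda/\epsilon)^{\frac12}\|A\|=\epsilon\|A\|\ .
\]
So $\xi$ is an $\ell_j^{-2}$-vacuum. Moreover, $M_{j+1}=\delta_\lambda\left(m_{\ell_{j+1}/2}[\delta_{1/2}(F)]\right)$ and $\ell_{j+1}/2\in[\ell_j/2,\ell_j]$. We use the identity $T-T'=(1-T')T-\left((1-T)T'\right)^*$ for self-adjoint operators, and Lemma~\ref{twoscales} in both orders. The result is
\[
\left|\left\langle\chi,\left(G(M_j)-G(M_{j+1})\right)\chi\right\rangle\right|\lesssim2^{-j/24}\ .
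\]
By clustering, $m_\ell[F]\Omega\to a\Omega$ as $\ell\to\infty$, so $\omega(G(M_j))\to G(a)=1$. The $M_j$ are localized in double cones which shrink to a point. By (\ref{point}), $G(M_j)\to1$ weakly on $\cH$, and hence on $\cK$ by normality. It remains to sum over $j\ge j_0$, with $j_0$ large.
\qed

\subsection{Conditioning on the rare event}

We now prove Proposition~\ref{mainprop}. Suppose that it fails for some $\eta$. Then there are averaged states $\varphi_i$, with vectors $\xi_i$ and energy densities $e_i$, and operators $X_i=A_i(g)\in\cA(O_1)$ such that
\[
\beta_i:=\varphi_i(X_i^2)>\eta\,\varphi_i(A_i)+i\left(\omega(A_i)+e_i\right),\qquad i=1,2,\ldots
\]
Let $\zeta_i=\beta_i^{-1/2}X_i\xi_i$, which is a unit vector. We differentiate the function $x\mapsto\zeta_i(x)$ and use $|\nabla w|\lesssim w$, (\ref{slow}) and $A_i^2\le A_i$. This gives
\[
\|\,|\sP|\,\zeta_i\|^2\lesssim\beta_i^{-1}\varphi_i(A_i)\le\eta^{-1}\ .
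\]
We can therefore fix $\Lambda$ and a smooth function $0\le\theta\le1$, supported in $\{|p|\le\Lambda\}$, such that the vectors $\chi_i=\theta(\sP)\zeta_i$ satisfy $\frac12\le\|\chi_i\|^2\le1$. Let $\sigma$ be a weak-$*$ limit point of the functionals $\langle\chi_i,\,\cdot\,\chi_i\rangle$ on $\fA$. Let $\overline\sigma$ be a weak-$*$ limit point of the averages of $\sigma\circ\alpha_y$ over growing cubes in $\R^d$. It is translation invariant, with total mass in $[\frac12,1]$.

\smallskip
\noindent{\bf 1st step:} $\overline\sigma$ is a multiple of a vacuum.

The operator $\theta(\sP)$ is the integral of $V(y)$ against a Schwartz function, and $YV(y)X_i=V(y)\,\alpha_{-y}(Y)X_i$. So Lemma~\ref{buchholz} gives, for $r\ge1$, $\nu\ge8$ and $Y\in\cA(O_r)$,
\begin{equation}
\|\one\{n\cdot\sP<-\nu\}\,Y\chi_i\|^2\lesssim\frac{e_i}{\beta_i}\,r^s\nu^{-1}\|Y\|^2,\qquad{\rm where}\quad\frac{e_i}{\beta_i}\to0\ .
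\label{inherited}
\end{equation}
Let $B=A(h)$ be as in (\ref{vaccrit}). It lowers $n\cdot\sP$ by at least some $\kappa>0$. Fix an integer $k$ with $k\kappa>2\Lambda+8$, and let $Y$ be any product of $k$ translates of $B$. Then $n\cdot\sP<-8$ on $Y\chi_i$. Since $Y$ is a norm limit of local operators, (\ref{inherited}) shows that $\|Y\chi_i\|\to0$. Thus $\sigma(Y^*Y)=0$ for all such $Y$, and the same holds for $\overline\sigma$.

Let $N_L$ be the average of $\alpha_\bx(B^*B)$ over $|\bx|\le L$. Distant spatial translates of $B$ and $B^*$ commute asymptotically in norm. Hence $N_L^k$ differs from an average of operators $Y^*Y$ by $o(1)$, as $L\to\infty$. By Jensen's inequality,
\begin{equation}
\overline\sigma(B^*B)=\overline\sigma(N_L)\le\overline\sigma(N_L^k)^{\frac1k}\longrightarrow0\ .
\label{jensen}
\end{equation}

\smallskip
\noindent{\bf 2nd step:} $\overline\sigma(F)=0$.

For $y\in O_1$ we have $\alpha_y(X_i)\in\cA(O_2)$. Since $\omega(X_i^2)\le\omega(A_i)$, (\ref{detector}) gives
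\[
\|EV(y)\zeta_i\|\le\beta_i^{-\frac12}\|E\,\alpha_y(X_i)\|\le\left(\frac{\omega(A_i)}{a\beta_i}\right)^{\frac12}\longrightarrow0\ .
\]
Thus $E\,\widehat h(\sP)\zeta_i\to0$ for every $h\in C_{\rm c}^\infty(O_1)$. Let $\Gamma$ be the set of $p$ with $n\cdot p\ge-8$ for the $2s$ coordinate directions. By Lemma~\ref{buchholz}, $\|\one\{\sP\notin\Gamma\}\zeta_i\|\to0$.

The set $\Gamma$ is a translate of a proper convex cone. The Fourier transform of a finite complex measure on $\Gamma$ is therefore the boundary value of a function analytic in a tube. If it vanishes on $O_1$, the measure is zero. By the Hahn--Banach theorem, the functions $\widehat h$ with $h\in C_{\rm c}^\infty(O_1)$ are dense in $C_0(\Gamma)$. Approximating $p\mapsto e^{-ip\cdot y}\theta(p)$, we conclude that $EV(-y)\chi_i\to0$ for {\em every} $y\in\R^d$. By dominated convergence, $\sigma(\alpha_y(F))=0$ for all $y$, and so $\overline\sigma(F)=0$.

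\smallskip
\noindent{\bf 3rd step:} The contradiction.

Let $j_0$ be given by Lemma~\ref{telescope} for our $\Lambda$. By the first two steps and Lemma~\ref{structure}, $\overline\sigma$ vanishes on all translates of all the $\delta_\lambda(F)$. In particular $\overline\sigma(M_{j_0})=0$. Since $0\le G(\tau)\le3\tau/a$, we get $\overline\sigma(G(M_{j_0}))=0$.

On the other hand, fix $y\in\R^d$. By (\ref{inherited}), the vector $V(-y)\chi_i$ satisfies the hypotheses of Lemma~\ref{telescope} for all large $i$. Hence $\sigma(\alpha_y(G(M_{j_0})))\ge\frac14$. Averaging over $y$ gives $\overline\sigma(G(M_{j_0}))\ge\frac14$. This contradiction proves Proposition~\ref{mainprop}. \qed

\section{Proof of the main theorem}\label{finish}

Part (1) was proved in \S\ref{warmup}. We assume (NM) and prove the other two.

\subsection{Domination by the vacuum}

\begin{Proposition}\label{domination}
There are constants $K\ge1$ and $C$ such that
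\[
\varphi(A)\le K^k\,\omega(A)+C\,2^{-kd}
\]
for all averaged states with $e\le1$, all integers $k\ge0$, and all $A\in\cA(O_{2^{-k}})$ with $0\le A\le1$.
\end{Proposition}

\noindent{\bf Proof:}
We prove a bound $\varphi(A)\le K_k\,\omega(A)+b_k$ by induction, starting from $K_0=0$ and $b_0=1$. Assume it at level $k$. The state $\varphi'=\varphi\circ\delta_{2^{-k}}$ satisfies it on $\cA(O_1)$, and has energy density at most $2^{-kd}$.

Let $A\in\cA(O_{1/2})$ with $0\le A\le1$, and let $X=A(g)$. Put $\tau=2^{-d-2}/C_0$ and $\eta=\tau/(2C_0)$. We have $X\le\min(X,\tau)+X^2/\tau$. We apply the induction hypothesis to $\min(X,\tau)/\tau$, and Proposition~\ref{mainprop} to $X^2$. With (\ref{slow}), this gives
\[
C_0^{-1}\varphi'(A)\le\varphi'(X)\le K_k\,\omega(A)+\tau b_k+\frac\eta\tau\,\varphi'(A)+\frac{C_\eta}\tau\left(\omega(A)+2^{-kd}\right)\ .
\]
The third term is half of the left-hand side. With $C'=2C_0C_\eta/\tau$, we may therefore take
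\[
K_{k+1}=2C_0K_k+C'\qquad{\rm and}\qquad b_{k+1}=2^{-d-1}b_k+C'2^{-kd}\ .
\]
Then $K_k$ grows at most exponentially, and $2^{kd}b_k$ stays bounded.
\qed

\subsection{From bounded operators to pointlike fields}

We prove Part (2). It is enough to show that
\begin{equation}
|\langle\psi,\Phi(f_R)\psi\rangle|\lesssim1\qquad{\rm whenever}\quad R\ge1\quad{\rm and}\quad\langle\psi,H\psi\rangle\le R^s\ .
\label{rescaled}
\end{equation}
Indeed, given any $\psi$, let $R=(1+\langle\psi,H\psi\rangle)^{1/d}$ and $\psi'=U_{1/R}^*\psi$. Then $\langle\psi',H\psi'\rangle\le R^s$, and $\langle\psi,\Phi(f)\psi\rangle=R^{[\Phi]}\langle\psi',\Phi(f_R)\psi'\rangle$.

Fix $\eta\in(0,1)$ such that $(1-\eta)d>[\Phi]+\eta$. Then fix an integer $M\ge d$ such that $K2^{[\Phi]-\eta M}<1$. Choose a real function $u\in C_{\rm c}^\infty(O_1)$ with integral one and vanishing moments of orders $1,\ldots,M-1$. Write $u^{(k)}=u_{2^{-k}}$. For any test function $h$, Taylor's formula gives $h*u_\lambda-h=O(\lambda^M)$ for $\lambda\le1$, in each Schwartz seminorm.

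Let $T$ be the closure of $\Phi(u)$, and let $T_\Lambda\in\cA(O_1)$ be the real part of $T\,\one\{|T|\le\Lambda\}$. On $C^\infty(H)$ we have $T^*T=\Phi(u)^2$. The spectral theorem thus gives, for $\chi\in C^\infty(H)$,
\[
\|(\Phi(u)-T_\Lambda)\chi\|\le\Lambda^{-M}\|\Phi(u)^{M+1}\chi\|\lesssim\Lambda^{-M}\|(1+H)^{M'}\chi\|
\]
for some $M'$. We define the bounded self-adjoint approximations
\[
A_k=2^{k[\Phi]}\,\delta_{2^{-k}}\left(T_{2^{\eta k}}\right)\in\cA(O_{2^{-k}}),\qquad\|A_k\|\le2^{k([\Phi]+\eta)}\ .
\]
Since $\delta_{2^{-k}}(H)\le H$, they satisfy
\begin{equation}
\|(\Phi(u^{(k)})-A_k)\chi\|\lesssim2^{k([\Phi]-\eta M)}\|(1+H)^{M'}\chi\|\ .
\label{truncation}
\end{equation}
Consequently $\langle\psi,A_k(f_R)\psi\rangle\to\langle\psi,\Phi(f_R)\psi\rangle$ as $k\to\infty$, for fixed $\psi$ and $R$. It remains to bound the increments, uniformly under the conditions in (\ref{rescaled}).

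For $k\ge1$, let $l=\lceil(1-\eta)k\rceil$ and
\[
B_k=(A_{k+1}-A_k)(u^{(l)})\in\cA(O_{2^{1-l}})\ .
\]
This operator is very small on the vacuum. Indeed, by (\ref{truncation}) and scaling,
\[
\|B_k\Omega\|\lesssim2^{k([\Phi]-\eta M)}+2^{l[\Phi]}\left\|\Phi\left(u*u^{(k+1-l)}-u*u^{(k-l)}\right)\Omega\right\|\lesssim2^{k([\Phi]-\eta M)}\ .
\]
Let $\varphi$ be the averaged state built from $\psi$ and $R$. It has $e\le1$, and $|f_R(x)|\lesssim R^{-d}w(x/R)^2$. Proposition~\ref{domination}, at level $l-1$, gives
\[
|\langle\psi,B_k(f_R)\psi\rangle|\lesssim\varphi(|B_k|)\lesssim K^k\|B_k\Omega\|+2^{-ld}\|B_k\|\ .
\]
Finally, $B_k(f_R)=(A_{k+1}-A_k)(f_R*u^{(l)})$ and $\|f_R*u^{(l)}-f_R\|_{L^1}\lesssim2^{-lM}\le2^{-ld}$. Therefore
\[
\left|\left\langle\psi,(A_{k+1}-A_k)(f_R)\psi\right\rangle\right|\lesssim\left(K2^{[\Phi]-\eta M}\right)^k+2^{k([\Phi]+\eta-(1-\eta)d)}\ .
\]
Both terms are summable, and $\|A_1(f_R)\|\lesssim1$. This proves (\ref{rescaled}) and Part (2). \qed

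\subsection{The lower bound}

Let $\psi$ be a smooth unit vector of charge $q$. Each vector $U(g_i)^*\psi$ has mean energy at most $2\langle\psi,D\psi\rangle$. The fields in (\ref{noether}) have dimension $d-1<d$, so Part (2) gives
\[
|q|=|\langle\psi,Q\psi\rangle|\lesssim\left(1+\langle\psi,D\psi\rangle\right)^{\frac{d-1}d}\ .
\]
The smooth vectors of charge $q$ form a core for $D$ in that sector. Taking the infimum over $\psi$ proves Part (3), and completes the proof of Theorem~\ref{maintheorem}. \qed

\section{A detailed example: the massless Dirac field}\label{example}

Since (NM) excludes states which are only required to be normal at short distances, it is worth seeing that it can hold. We verify it, together with (N3), for the massless Dirac field in $d=4$. The other hypotheses are standard for this model. The techniques are those commonly used for the split property of free fermions (see, e.g.,~\cite{Summers}).

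\subsection{Almost local modes and the split property}

Let $\mathfrak{h}=L^2(\R^3;\mathbb{C}^4)$. Let $S$ be the sign of the Dirac Hamiltonian, which anticommutes with $\gamma^0$. For a projection $p$ on $\mathfrak{h}$, let $\cF[p]$ be the von Neumann algebra generated by the time-zero fields smeared in $p\mathfrak{h}$. If $\mathbb{B}_r$ is the spatial ball of radius $r$, then $\cF(O_r)=\cF[\one_{\mathbb{B}_r}]$. We write $X\equiv Y$ when $X-Y$ is trace class.

The Foldy--Wouthuysen unitary $W=(1+\gamma^0S)/\sqrt2$ satisfies $WSW^*=\gamma^0$. Hence the projections $p_Z=W^*\one_ZW$, for $Z\subset\R^3$, commute with $S$. Away from the origin, the convolution kernel of $W$ is smooth and homogeneous of degree $-3$. It follows that
\begin{equation}
\one_ZW\one_{Z'}\equiv0\quad\mbox{if ${\rm dist}(Z,Z')>0$ and one of the two sets is bounded.}
\label{pseudolocal}
\end{equation}

By (\ref{pseudolocal}), $p_{\mathbb{B}_3}\equiv\one_{\mathbb{B}_2}+c$, where $c$ is the compression of $p_{\mathbb{B}_3}$ to $\mathbb{B}_4\setminus\mathbb{B}_2$. Then $c^2\equiv c$, so the projection $p=\one_{\mathbb{B}_2}+\one\{c>\frac12\}$ satisfies $p\equiv p_{\mathbb{B}_3}$ and $[p,S]\equiv0$. The vacuum restricts on $\cF[p]$ to a gauge invariant quasi-free state whose covariance $\varrho$ has ${\rm tr}(\varrho-\varrho^2)<\infty$. Such a state is a type~I factor state~\cite{PowersS}. Hence (N3) holds with $\mathcal{M}=\cF[p]$.

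We will also use a standard perturbation fact. Suppose $\|(1-p')p\|_1\le\eta$ in trace norm, with $\eta$ small. Then a unitary at trace norm distance $O(\eta)$ from the identity maps $p\mathfrak{h}$ into $p'\mathfrak{h}$. It is implemented by an even unitary of the CAR algebra, at distance $O(\eta)$ from the identity~\cite{Araki}. So every even contraction in $\cF[p]$ is conjugate, by this unitary, to an even contraction in $\cF[p']$ at distance $O(\eta)$.

\subsection{A proof of (NM)}

Let $\sigma$ be a vacuum which is weakly continuous on the unit ball of $\fA\cap\cA(O_r)$. The even CAR algebra is contained in $\fA$. Let $b$ annihilate a particle or antiparticle whose momentum lies in a compact set away from zero. Then $Y=b\,\alpha_\bx(b)$ lowers the energy, so $\sigma(Y^*Y)=0$. The argument in (\ref{jensen}), with $k=2$, gives $\sigma(b^*b)=0$. Hence $\sigma=\omega$ on the even CAR algebra. By Kaplansky's density theorem, $\sigma=\omega$ on $\fA\cap\cA(O_r)$.

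We extend $\sigma$ to the norm closure of all local operators by $A\mapsto\sigma(A(g_r))$. The extension is a translation invariant state which equals $\omega$ on $\cA(O_{r/2})$.

Fix $R>0$. Cover $\mathbb{B}_{2R}$ by disjoint cubes $Z_1,\ldots,Z_N$, each with closure inside an open ball $\mathbb{B}^{(i)}$ of radius $r/2$. Let $\eta$ be small. By (\ref{pseudolocal}), there are projections $p_i\le p_{Z_i}$ of finite codimension, commuting with $S$, such that $\|(1-\one_{\mathbb{B}^{(i)}})p_i\|_1\le\eta$. Let $\Pi_i\in\cF[p_i]$ be the projection onto states with no particle or antiparticle in $p_i\mathfrak{h}$. It is within $O(\eta)$ of a translate of $\cA(O_{r/2})$, and $\omega(\Pi_i)=1$. The $\Pi_i$ commute, so their product $\Pi$ satisfies $\sigma(\Pi)\ge1-O(N\eta)$.

Again by (\ref{pseudolocal}), there is a finite rank projection $p_0$, commuting with $S$ and orthogonal to the other $p_i$, such that $p'=p_0+\cdots+p_N$ satisfies $\|(1-p')\one_{\mathbb{B}_R}\|_1\le\eta$. A contraction $A\in\cA(O_R)$ is thus within $O(\eta)$ of a conjugate $A'\in\cF[p']$. We have $\Pi A'\Pi=A''\Pi$ for an even contraction $A''$ in the finite-dimensional algebra $\cF[p_0]$, where $\sigma$ and $\omega$ agree. Up to errors $O((N\eta)^{1/2})$,
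\[
\sigma(A)\simeq\sigma(\Pi A'\Pi)\simeq\sigma(A'')=\omega(A'')=\omega(A')\simeq\omega(A)\ .
\]
Since $N$ does not depend on $\eta$, and $R$ is arbitrary, we conclude that $\sigma=\omega$. \qed

\medskip
Theorem~\ref{maintheorem} therefore recovers the exponent $\frac43$ found in \S\ref{intro}. The example also shows that the exponent in Part (2) cannot be lowered for the current.

\end{document}
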